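\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{teono}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[teo]{Assumption}
\newtheorem{rmk}[teo]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\mc}{\mathcal}
\newcommand{\hot}{\widehat\otimes}
\newcommand{\U}{\mathrm U}
\newcommand{\Drig}{\mathrm D_{\mathrm{rig}}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spm}{Spm}

\title[Families of cuspforms over the whole weight space]{Families of cuspforms over PEL type Shimura varieties cover the whole weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
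Let $p>2$ be a prime and let $\mc E\to\mc W$ be Brasca's cuspidal eigenvariety of a PEL Shimura variety of type (A) or (C). We prove that every irreducible component of $\mc E$ surjects onto a connected component of $\mc W$, and that it is either finite over it or has infinitely many points in every fiber. Thus the system of eigenvalues of a finite slope cuspform deforms over any connected affinoid containing its weight, and every $p$-adic weight carries infinitely many such systems. The main step is the construction, from $(\varphi,\Gamma)$-modules, of an analytic function on $\mc E$ that separates small slopes from large ones.
\end{abstract}

\maketitle

\section*{Introduction}
This paper is about how far a $p$-adic family of eigenforms can be continued. Coleman \cite{Col} showed that an overconvergent eigenform of finite slope for $\mathrm{GL}_{2/\Q}$ moves in a family over some neighbourhood of its weight. Andreatta, Iovita, and Pilloni \cite{AIP} proved this for Siegel cuspforms, and Brasca \cite{Bra} for cuspforms over PEL Shimura varieties with dense ordinary locus. The class of Shimura varieties was later enlarged by Hernandez \cite{Her} and by Boxer and Pilloni \cite{BP}. In these results the neighbourhood is small and depends on the form. Globally, the theory of Fredholm series shows only that an irreducible component of an eigenvariety has Zariski open image in the weight space, see \cite[Theorem~B]{CM} and \cite[\S6.4]{Che}. Nothing in that theory prevents all the slopes on a component from tending to infinity at some weight.

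Previous work on this problem concerns the valuative criterion of properness: a family over a punctured disk should extend across the puncture. For the eigencurve it was proved by Diao and Liu \cite{DL}, after Buzzard and Calegari \cite{BuC}. Hattori and Newton \cite{HN} deduced that the components of finite degree are finite over the weight space. For Hilbert eigenvarieties the criterion has been proved by Zhu \cite{Zhu}, under a condition on the Sen weights when there are several primes above $p$. However, properness does not give surjectivity for components of infinite degree. If $g$ is entire, not a polynomial, and $g(0)=0$, then the curve $1+xg(T)=0$ satisfies the criterion and has no point above $x=0$.

We show that no weight is ever missed. We work in the setting of \cite{Bra}: the PEL datum is of type (A) or (C), the prime $p>2$ is unramified, and the ordinary locus is dense. Let $\mc E\to\mc W$ be the cuspidal eigenvariety, $\mathbb T$ the Hecke algebra, and $\mathrm S^{\dagger\chi}$ the space of overconvergent locally analytic cuspforms of weight $\chi$.

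\begin{teono}
Let $\mc C$ be an irreducible component of $\mc E$, lying over the connected component $\mc W_0$ of $\mc W$.
\begin{enumerate}
\item The map $\mc C(\Cp)\to\mc W_0(\Cp)$ is surjective.
\item Either $\mc C\to\mc W_0$ is a finite morphism, or its fiber above every point of $\mc W_0(\Cp)$ is infinite.
\end{enumerate}
\end{teono}

\begin{teono}
\leavevmode
\begin{enumerate}
\item Let $f\in\mathrm S^{\dagger\chi}$ be an eigenform of finite slope and let $\mc U\subset\mc W$ be \emph{any} connected affinoid open containing $\chi$. There are an irreducible affinoid $\mc V$, a surjective morphism $\mc V\to\mc U$ with finite fibers, and a family $\mathbb T\to\mc O(\mc V)$ of finite slope cuspidal systems of eigenvalues that passes through the one of $f$.
\item For every $\chi\in\mc W(\Cp)$, infinitely many systems of eigenvalues of finite slope appear in $\mathrm S^{\dagger\chi}$.
\end{enumerate}
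\end{teono}

For $\mathrm{GL}_{2/\Q}$ and integral weights, the last statement is due to Coleman \cite[Appendix~I]{Col}. Both theorems come from a single fact, Theorem~\ref{teo: main}: the degree of a factor of the Fredholm determinant of the $\U$-operator, finite or infinite, does not drop at any weight. The valuative criterion is the case of degree one. Our argument uses the Galois representations attached to classical cuspforms. In this generality they rest on Shin's weak transfer \cite{Shi}, whose only hypothesis, the weighted fundamental lemma, is proved in the recent preprint of Halleck-Dub\'e \cite{Hal}.

The paper is organized as follows. In Section~\ref{sec: data} we isolate the properties of an eigenvariety that we need and we write all its $(\varphi,\Gamma)$-modules on one annulus. Section~\ref{sec: cut} is the heart of the proof. A crystalline period of slope $h$ is a Laurent series whose dominant terms have degree comparable to $h$. Truncating a spectral projector of the Lie algebra of $\Gamma$, we obtain a function that is close to $1$ in slope at most $h$ and close to $0$ in somewhat larger slope, and whose size is only polynomial in $h$. In Section~\ref{sec: deg} we apply the maximum principle to a norm of this function, and we see that points of small slope cannot disappear. In Section~\ref{sec: eigen} we treat Brasca's eigenvariety. The idea of studying holes through the local Galois representation is that of \cite{DL}, although we do not use de Rham periods. The projector is suggested by the theory of $p$-adic exponents of Robba, Christol--Mebkhout, and Dwork, see \cite[Chapter~13]{Ked}.

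\subsection*{Open questions}
\begin{itemize}
\item We expect the theorems to hold for all Shimura data, but we cannot dispense with Galois representations. In particular we prove nothing for the exceptional ones.
\item The map $\mc V\to\mc U$ need not be finite. We do not know whether a form of slope $h$ always lies in a \emph{finite} family over a ball whose radius is polynomial in $1/h$.
\end{itemize}

\begin{notation}
We normalize the valuation of $\Cp$ by $v(p)=1$. For $s>0$ we set $|\sum x_kX^k|_s=\sup_k|x_k|p^{-ks}$, and for vectors and matrices we take the maximum over the entries. If $I$ is a compact interval, $\mc O_I$ is the ring of functions on the annulus $v(X)\in I$ over $\Cp$, with norm $|\cdot|_I=\max_{s\in I}|\cdot|_s$. For irrational $s$ the ring $\mc O_s=\mc O_{[s,s]}$ is a field.

A Fredholm series is an entire series $Q=1+\sum_{n\ge1}q_nT^n$. Its degree is $\sup\{n: q_n\neq0\}\le\infty$, where $q_0=1$, and the slope of a zero $T$ is $-v(T)$. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on the data that have been fixed.
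\end{notation}

\section{Trianguline families} \label{sec: data}
\subsection{The data}
Let $\mc U$ be a closed polydisk over a finite extension of $\Q_p$ and let $w\colon\mc X\to\mc U$ be a normal rigid space over it. Let $u\in\mc O(\mc X)^\ast$ be such that $|u|\le1$ and $(w,u^{-1})\colon\mc X\to\mc U\times\mathbb A^1$ is finite. We set $\slope(y)=v(u(y))$. Let $K/\Q_p$ be finite, of residue degree $f$, and let $t\colon G_K\to\mc O(\mc X)$ be a continuous pseudocharacter of dimension $n$.

We use $(\varphi,\Gamma)$-modules in families as in \cite{KPX}. We write $D(\alpha)$ for the twist of $D$ by the rank one module with a $\Gamma$-invariant basis on which $\varphi^f$ acts by $\alpha$.

\begin{ass} \label{ass}
\leavevmode
\begin{enumerate}
\item[(a)] For all $\chi\in\mc U(\Cp)$ and $h\ge2$, the function $u$ takes at most $h^C$ values on the points above $\chi$ of slope at most $h$.
\item[(b)] There are a reduced affinoid algebra $S$, a continuous pseudocharacter $t_S\colon G_K\to S$, and a morphism $\mc X\to\Spm(S)$ that pulls $t_S$ back to $t$.
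\item[(c)] There are continuous characters $\eta_1=1,\eta_2,\dots,\eta_n\colon G_K\to\mc O(\mc U)^\ast$ and functions $\alpha_1,\dots,\alpha_n\in\mc O(\mc X)^\ast$, with
\[
|v(\alpha_i(y))|\le C(1+\slope(y)),\qquad v(\alpha_1(y))\ge c\slope(y)-C,
\]
such that the following holds. Every irreducible affinoid open $Y\subset\mc X$ has a normal irreducible finite cover $Y'$, and a dense Zariski open $Y''\subset Y'$ carries a locally free family $V$ of representations, with trace $t$ and semisimple fibers. Locally on $Y''$, the module $\Drig(V)$ has a filtration whose graded pieces are the $\Drig(\eta_i)(\alpha_i)$, the first one being the subobject.
\end{enumerate}
\end{ass}

The first three sections are devoted to the following
\begin{teo} \label{teo: deg}
Suppose that Assumption~\ref{ass} holds. Let $\mathbb D$ be the closed unit disk over $\Cp$, with a morphism to $\mc U$. Let $Q$ be a Fredholm series over $\mathbb D$ whose zero locus is contained in the image of $\mc X\times_{\mc U}\mathbb D$. Then $\deg Q(x,T)=\deg Q$ for all $x\in\mathbb D(\Cp)$.
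\end{teo}

\subsection{A uniform trivialization}
The algebra $S[G_K]/\ker(t_S)$ is finite over $S$. Indeed, it has finite dimension at each generic point of $S$, so $a\mapsto(t_S(ag_i))_i$ embeds it in $S^m$ for suitable $g_1,\dots,g_m\in G_K$. This also shows that $G_K$ maps continuously to it. Together with the $\eta_i$ we get a continuous homomorphism $\varrho$ from $G_K$ to the units of the Banach algebra
\[
\mc A=S[G_K]/\ker(t_S)\times\mc O(\mc U)^n.
\]
The characters $\eta_i$ are $\mc A$-modules. So are the families $V$, since their fibers are semisimple.

For $L/K$ finite, the Robba ring of $L$ is a ring of Laurent series in a variable $X$, with coefficients in an unramified extension of $\Q_p$. We embed this extension in $\Cp$, and for $r_0$ small we write $\mc R$ for the ring of functions on $0<v(X)\le r_0$ over $\Cp$. A suitable power of $\varphi^f$ is linear. We denote it by $\varphi_q$ on modules and by $\varphi_0$ on series, so $|\varphi_0(x)|_s=|x|_{qs}$ for a power $q$ of $p$. The Lie algebra of $\Gamma$ acts by an operator $\nabla$ on modules and by a nonzero derivation $\nabla_0$ on $\mc R$.

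\begin{prop} \label{prop: triv}
There are $L$ and $r_0$ with the following property. Let $V$ be a finite projective module over an affinoid algebra, with a continuous linear action of $\mc A$. After the above extension of scalars, $\Drig(V_{|G_L})$ has the model $V\hot\mc R$, with $\nabla=\nabla_0+N$ and $\varphi_q=\Phi\varphi_0$. Here $N$ and $\Phi^{\pm1}$ are Laurent series with coefficients in $\mc A\hot\Cp$, independent of $V$, that converge for $0<v(X)\le r_0$ and $0<v(X)\le r_0/q$ respectively.
\end{prop}
\begin{proof}
We run the Tate--Sen argument of Berger and Colmez once, for $\varrho$. Choose the norm of $\mc A$ so that $\varrho(G_K)$ lies in the unit ball, and choose $L$ so that $\varrho(G_L)$ is close enough to $1$. By \cite[Propositions~3.2.6 and 4.2.1]{BeC} there is a unit $m$ of $\mc A\hot\widetilde{\mathbf B}^\dagger$ such that the cocycle $\sigma\mapsto m^{-1}\varrho(\sigma)\sigma(m)$ on $G_L$ factors through $\Gamma_L$ and has values in $\mc A\hot\mathbf B^\dagger_L$. By \cite[Lemme~3.2.5]{BeC} the element $m^{-1}\varphi(m)$ lies in the same ring, after replacing $m$ by some $\varphi^k(m)$. These results are stated for matrix algebras over a commutative Banach algebra. Their proofs \cite[\S3.2]{BeC} use only sums, products, inverses of elements close to $1$, and operators acting on the period ring, so they apply to $\mc A$.

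By the uniqueness in \cite[Th\'eor\`eme~4.2.9]{BeC}, the overconvergent $(\varphi,\Gamma_L)$-module of $V$ is $m(V\hot\mathbf B_L^\dagger)$. We obtain $N$ by taking the logarithm of the action of an element of $\Gamma_L$ close to $1$.
\end{proof}

On an annulus where $\nabla_0(X)$ has no zeros we set $\theta=(X/\nabla_0(X))\nabla$. It is a differential operator over $\theta_0=X\frac{d}{dX}$.

\subsection{The graded pieces}
From now on we fix $\chi\in\mc U(\Cp)$.
\begin{lemma} \label{lemma: rank one}
There are a closed ball $B_0$ around $\chi$, a compact interval $J\subset(0,r_0/q]$ of positive length on which $\theta$ is defined, and generators $\epsilon_i$ of $\Drig(\eta_i)$ over $\mc O(B_0)\hot\mc O_J$ with the following property. Write $\theta\epsilon_i=g_i\epsilon_i$. Then $g_1=0$, and each $i$ is of one of two types.
\begin{enumerate}
\item[(I)] We have $g_i\in\mc O(B_0)$ and $g_i(\chi)\in\Z_p$.
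\item[(II)] The operator $\theta_0+g_i(\chi)$ is bijective on $\mc O_I$ for every $I\subset J$ with irrational, possibly equal, endpoints.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $\epsilon_1=1$ and we treat the other indices one at a time, shrinking an open interval. Consider the intrinsic radius of convergence of the rank one differential module at $\chi$. It is continuous and piecewise log-affine \cite[Theorem~11.3.2]{Ked}.

If it is identically $1$, there is a generator with $g_i(\chi)\in\Z_p$ by \cite[Theorem~13.6.1]{Ked}. Write $g_i-g_i(\chi)=\sum_k\delta_kX^k$. On a smaller annulus and a small ball the series $\exp(-\sum_{k\ne0}\delta_kX^k/k)$ converges, and multiplying the generator by it gives (I).

Otherwise the radius is log-affine and smaller than $1$ on an open subinterval. Every extension of the trivial module by ours then splits, over the open annulus \cite[Theorem~12.4.2]{Ked} and over each field $\mc O_s$ \cite[Theorem~10.6.2]{Ked}. There are no horizontal sections either. So $\theta_0+g_i(\chi)$ is bijective on all these rings, and the inverses agree on Laurent polynomials. The inverse is bounded for the norms at the endpoints of $I$, so it extends to $\mc O_I$.
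\end{proof}

We call \emph{exponents} the $g_i(\chi)$ of type (I), counted with multiplicity. We fix $I=[r-\varepsilon,r+\varepsilon]$ in the interior of $J$, with $\varepsilon>0$ and $r\pm\varepsilon$ irrational. For an integer $j\ge1$, let $B_j\subset B_0$ be the ball of radius $p^{-j-j_1}$ around $\chi$. Here the integer $j_1$ is chosen so that $|g_i(\chi')-g_i(\chi)|_J\le p^{-j}$ for all $\chi'\in B_j$.

\section{The cut-off function} \label{sec: cut}
A \emph{good point} is a $\overline\Q_p$-point $y$ of some $Y''$ that lies above $B_0$. We regard $V_y$ as a $\Cp$-vector space. It has a norm for which the unit ball of $\mc A$ acts by contractions. Choosing an almost orthonormal basis, we identify $V_y$ with $\Cp^n$ in such a way that $\mc A\to\mathrm M_n(\Cp)$ has norm at most $p$. By Proposition~\ref{prop: triv}, the matrices of $\theta$ and $\Phi^{\pm1}$ are then bounded on compact annuli, independently of $y$. No constant in this section depends on $y$ or on $Y$.

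\subsection{An adapted basis}
\begin{lemma} \label{lemma: basis}
Let $\ell\ge1$ and let $y$ be a good point with $\slope(y)\le\ell$.
\begin{enumerate}
\item There is a nonzero $b\in\mc O_I^n$ such that
\[
\theta b=0,\qquad |b|_I\le p^{C\ell}|b|_r,\qquad |b|_{r+\varepsilon}\le p^{C-c\slope(y)}|b|_r.
\]
\item There is $\gamma\in\mathrm{GL}_n(\mc O_I)$, with $|\gamma^{\pm1}|_I\le p^{C\ell}$, such that $\gamma^{-1}\theta\gamma$ is upper triangular with diagonal entries $\theta_0+g_i(w(y))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_i$ be the steps of the filtration, and let $f_i\in\wedge^iM_i$ be the product of the first $i$ generators of the graded pieces. For the moment we use the generators given by Proposition~\ref{prop: triv}. Then $\Phi\varphi_0(f_i)$ equals $\beta_if_i$ times a unit, where $\beta_i$ is a fixed positive power of $\alpha_1\cdots\alpha_i(y)$. This unit and its inverse are uniformly bounded on compact annuli. A priori $f_i$ converges and has no zeros only for $v(X)$ small. The equation propagates both properties to $0<v(X)\le r_0$, so the filtration is defined on this annulus. The same argument applies in families over $Y''$.

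The function $F_i(s)=-\log_p|f_i|_s$ is concave, and the equation gives
\[
F_i(qs)-F_i(s)=v(\beta_i)+O(1)
\]
on compact sets. By concavity, the derivatives of $F_i$ at $s\in J$ lie between
\[
\frac{v(\beta_i)-C}{(q-1)s}\quad\text{and}\quad\frac{q(v(\beta_i)+C)}{(q-1)s}.
\]
They are therefore $O(\ell)$, and those of $F_1$ are at least $c\slope(y)-C$. Passing to the generators $\epsilon_i$ changes them by $O(1)$. This proves (1), with $b=f_1$.

We scale $f_i$ so that $p^{-1}\le|f_i|_r\le1$. We claim that there is an $\mc O_I$-linear form $L_i$ on $\wedge^i\mc O_I^n$ with $L_i(f_i)=1$ and $|L_i|_I\le p^{C\ell}$. Let $x$ be a coordinate of $f_i$ with $|x|_r=|f_i|_r$. The convex function $\log_p|x|_s$ is at most $C\ell$ on $J$ and at least $-1$ at $r$, so its derivatives are $O(\ell)$ near $I$. Hence $x$ is a unit of $\mc O_I$ times a monic polynomial $x_0$ of degree $Z\le C\ell$, with all its roots in the annulus. Since $|x_0|_I\le1$, we have $x_0=L(f_i)$ for a linear form $L$ with $|L|_I\le p^{C\ell}$.

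Now $f_i$ satisfies the differential equation $\theta f_i=(g_1+\dots+g_i)f_i$, whose coefficients are bounded. So for every linear form $L$ we have $\frac{d}{dX}L(f_i)=L'(f_i)$ with $|L'|_I\le C|L|_I$. Differentiating $Z$ times and dividing by $Z!$, whose valuation is at most $Z$, proves the claim.

Let $m_1=f_1$, and for $i>1$ let $m_i$ be the contraction of $f_i$ with $L_{i-1}$. Then $m_i\in M_i$ and $f_{i-1}\wedge m_i=\pm f_i$. Consequently $\theta m_i\equiv g_im_i$ modulo $M_{i-1}$. The matrix $\gamma$ with columns $m_i$ has determinant $\pm f_n$, whose inverse is $\pm L_n$. This proves (2).
\end{proof}

\subsection{The projector}
If $A$ is an operator on $\mc O_I^n$, we write $\|A\|$ for the larger of its norms for $|\cdot|_{r-\varepsilon}$ and $|\cdot|_{r+\varepsilon}$, and $\|A\|_r$ for its norm for $|\cdot|_r$. Let $|A|_{kl}$ be the norm, for $|\cdot|_r$, of the block of $A$ that goes from $\Cp^nX^l$ to $\Cp^nX^k$. Comparing the three norms on monomials gives
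\begin{equation} \label{eq: decay}
|A|_{kl}\le\|A\|\,p^{-\varepsilon|k-l|}.
\end{equation}
In particular $\|A\|_r\le\|A\|$.

Let $j$ be large. We work over an affinoid of $Y''_{\Cp}$ that lies above $B_j$ and on which the filtration exists, and we let $\lambda$ vary on the circle $v(\lambda)=j-\frac12$. Each $\lambda-\theta_0-g_i$ is invertible, analytically in $y$ and $\lambda$, and its inverse has norm at most $p^j$. For type (I), the operator is diagonal and its entries $\lambda-k-g_i$ have valuation at most $j-\frac12$. For type (II), it is a small perturbation of $-\theta_0-g_i(\chi)$. It follows that $\lambda-\theta$ is invertible. We write
\[
(\lambda-\theta)^{-1}=\sum_{m\in\Z}R_m\lambda^m,\qquad e=R_{-1}.
\]
The matrix coefficients of $e$ are analytic in $y$.

\begin{lemma} \label{lemma: proj}
There is $C_0$ such that, at every good point above $B_j$, we have $e^2=e$, $eb=b$, and $\|e\|\le p^{C_0j}$. The operator $e$ preserves the filtration. On a graded piece of type (II) it is zero. On one of type (I) it is the projector on the monomials $X^k$ with $k+g_i(\chi)\equiv0\pmod{p^j}$.
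\end{lemma}
\begin{proof}
The relations $R_{m-1}-\theta R_m=\delta_{m,0}$ give $R_{-1-m}=\theta^me$ and $1-e=-\theta^{m+1}R_m$ for $m\ge0$. So $e(1-e)=-\theta R_{-1-m}R_m$, which tends to zero on each vector as $m\to\infty$. We have $eb=b$ because $(\lambda-\theta)^{-1}b=b/\lambda$. The action on the graded pieces is read from their resolvents.

Let $s=r\pm\varepsilon$. The graded pieces of $\mc O_s^n$ are lines over a field, so their subquotient norms are multiples of $|\cdot|_s$. On each of them the resolvent therefore has norm at most $p^j$. Since $\theta$ is uniformly bounded, induction on the filtration gives $\|(\lambda-\theta)^{-1}\|\le Cp^{nj}$. The bound on $e$ follows from Cauchy's inequality.
\end{proof}

\subsection{Truncation}
Let $\pi_R$ be the projector on the monomials $X^k$ with $|k|\le R$.
\begin{lemma} \label{lemma: trunc}
There is an integer $C_1$ with the following property. Let $j\le h\le\ell$ be integers, with $j$ large, and set $R=C_1\ell$ and $\delta=p^{-\ell-(n+1)C_0j}$. Suppose that $4R<p^j$ and that no exponent is congruent modulo $p^j$ to an integer $k$ with $h<|k|\le2R$. Let $n_0\ge1$ be the number of exponents congruent to an integer $k$ with $|k|\le h$. If $y$ is a good point above $B_j$ with $\slope(y)\le\ell$, then $E=\pi_Re\pi_R$ satisfies
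\[
\|E^2-E\|_r\le\delta,\qquad |b-\pi_Rb|_r\le\delta|b|_r.
\]
Moreover, exactly $n_0$ eigenvalues of $E$ are within $\delta$ of $1$, and the others are within $\delta$ of $0$.
\end{lemma}
\begin{proof}
Write $\tilde e=\gamma^{-1}e\gamma=d+z$, with $d$ diagonal and $z$ strictly upper triangular. By Lemma~\ref{lemma: proj} and the hypothesis, $d=d'+d''$, where $d'$ projects on $n_0$ monomials of degree $|k|\le h$ and $d''$ projects on monomials of degree $|k|>2R$. Since $\tilde e$ is idempotent and $z^n=0$, we have
\[
\tilde e=\tilde e^{\,n}-z^n=\sum_{i=0}^{n-1}\tilde e^{\,i}\,d\,z^{n-1-i}.
\]
Replacing $d$ by $d'$ and by $d''$ in this sum, and conjugating back, we get $e=e'+e''$. The operator $e'$ has finite rank. Its trace is $n_0$, because the terms containing $z$ are strictly triangular. All the factors have norm at most $p^{C\ell}$, so \eqref{eq: decay} gives
\[
|e'|_{kl}\le p^{C\ell-\varepsilon(|k|+|l|)},\qquad |e''|_{kl}\le p^{C\ell-\varepsilon R}\ \text{ if }\min(|k|,|l|)\le R.
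\]
Here $C$ does not depend on $C_1$. For $C_1$ large it follows that $E-E^2=\pi_Re(1-\pi_R)e\pi_R$ has norm at most $\delta$, and that $|\tr E-n_0|\le\delta$. The bound on $b-\pi_Rb$ follows in the same way from $|b|_I\le p^{C\ell}|b|_r$.

Each eigenvalue of $E$ is now within $\delta$ of $0$ or $1$. If $n_1$ of them are near $1$, then $|n_1-n_0|\le\delta$ in $\Cp$. Both integers lie between $0$ and $n(2R+1)$, which is less than $\delta^{-1}$ for $j$ large. Hence they are equal.
\end{proof}

\begin{prop} \label{prop: cut}
There are integers $M>M_0>1$ with the following property. Let $j\le h$ be integers, with $j$ large and $2Mh<p^j$. Suppose that
\begin{equation} \label{eq: gap}
\text{no exponent is congruent modulo $p^j$ to an integer $k$ with $h<|k|\le Mh$.}
\end{equation}
Set $H=M_0h$. There is an analytic function $a$ on $\{y\in\mc X_{\Cp}: w(y)\in B_j,\ \slope(y)\le2H\}$ such that
\[
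|a|\le p^{Cj},\qquad |a(y)-1|\le p^{-h}\ \text{if }\slope(y)\le h,\qquad |a(y)|\le p^{-1}\ \text{if }\slope(y)\ge H.
\]
\end{prop}
\begin{proof}
We choose $M_0$ below and we set $M=4C_1M_0$ and $R_0=C_1h$. With $n_0$ as in Lemma~\ref{lemma: trunc}, we define
\[
a=\tr\wedge^{n_0}(\pi_{R_0}e\pi_{R_0}).
\]
We first prove the inequalities at good points. The first one follows from Lemma~\ref{lemma: proj}, and the second one from Lemma~\ref{lemma: trunc} with $\ell=h$.

Suppose that $H\le\slope(y)\le2H$ and apply Lemma~\ref{lemma: trunc} with $\ell=2H$. Then $a=\tr\wedge^{n_0}(\pi_{R_0}E)$. Put $A=p^{C_0j}$. On the image of $\pi_R$, the operator
\[
E_0=\tfrac12+(E-\tfrac12)\bigl(1+4(E^2-E)\bigr)^{-1/2}
\]
is an idempotent of rank $n_0$, with $\|E_0-E\|_r\le\delta A$ and $\|E_0\|_r\le A$. Since $eb=b$, the vector $b_0=E_0\pi_Rb$ satisfies $|b_0-b|_r\le\delta A|b|_r$. By Lemma~\ref{lemma: basis} we have
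\[
|\pi_{R_0}b|_r\le p^{\varepsilon R_0}|b|_{r+\varepsilon}\le p^{C+\varepsilon R_0-cH}|b|_r.
\]
Thus $|\pi_{R_0}b_0|_r\le\delta'|b_0|_r$, where $\delta'=\max(\delta A,p^{C+\varepsilon R_0-cH})$. Complete $b_0$ to an orthogonal basis of the image of $E_0$. We see that $\wedge^{n_0}\pi_{R_0}$ has norm at most $\delta'$ on the top exterior power of this image. Hence $|a|\le\delta'A^n$. Since $j\le h$, this is at most $p^{-1}$ if $M_0$ is large enough.

Now let $Y$ be a connected component of the affinoid $\{\slope\le2H\}\subset\mc X$, and restrict everything to $B_j$. The function $a$ is analytic on $Y''$. Good points are dense for the $p$-adic topology, so $a$ is bounded, and it extends to the normal space $Y'$ by Riemann's extension theorem. By Proposition~\ref{prop: triv}, its value at a good point depends only on the isomorphism class of $V_y$. As $V_y$ is semisimple, this class depends only on the image of $y$ in $Y$. So $a$ is the pullback of its normalized trace to $Y$. The inequalities hold everywhere by density.
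\end{proof}

\section{The degree of a Fredholm series} \label{sec: deg}
In this section we prove Theorem~\ref{teo: deg}. We may take $x=0$, and we let $\chi$ be its image in $\mc U$. A Fredholm series is a convergent product of irreducible ones \cite[\S4.2]{Con}, and degrees add. So we may assume that the zero locus of $Q$ is reduced and irreducible.

Let $\mathbb D_j\subset\mathbb D$ be the disk $v(x)\ge j+j_2$, where the integer $j_2$ is such that $\mathbb D_j$ maps to $B_j$. Let $N_j(h)$ be the number of slopes at most $h$ of the Newton polygon of $Q$ for the Gauss norm of $\mathbb D_j$. Let $N_\ast(h)$ be the same number for $Q(0,T)$. At a general point of $\mathbb D_j$, the zeros of slope at most $h$ are simple and there are $N_j(h)$ of them. Assumption~\ref{ass}(a) then gives
\begin{equation} \label{eq: growth}
N_j(h)\le h^C\qquad(h\ge2).
\end{equation}

\begin{lemma} \label{lemma: count}
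For $j$, $h$, and $H$ as in Proposition~\ref{prop: cut}, we have
\[
N_\ast(H)\ge N_j(h)-\frac{Cj}{h}N_j(H).
\]
\end{lemma}
\begin{proof}
Choose an irreducible component of $\mc X\times_{\mc U}\mathbb D$ that surjects onto the zero locus of $Q$, and let $m$ be the degree of this map. Let $\mc Y$ be the part of its normalization where $x\in\mathbb D_j$ and $\slope\le2H$. We pull $a$ back to $\mc Y$.

We rescale $x$ and $T$ so that these two conditions define the unit bidisk, and we substitute $x=z+T^L$. For $L$ large, $Q(z+T^L,T)$ is distinguished in $T$. By Weierstrass preparation $\mc Y$ is then finite and flat over the unit disk with coordinate $z$. Counted with multiplicity, each of its fibers covers $m$ times the zeros of $Q(z+T^L,T)$ in $|T|\le1$.

Slope at most $H$ now means $|T|\le p^{-H}$. Increasing $L$, we have $|Q(z+T^L,T)-Q(z,T)|<1$ on this region. Since the constant term is $1$, for each $z$ the two series have the same Newton polygon up to slope $H$.

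Choose $\tau\in\Cp$ with $v(\tau)=h$, such that $v(a-1-\tau)\le h$ at the finitely many points above $z=0$. Let $F\in\Cp\langle z\rangle$ be the norm of $a-1-\tau$. The points of slope greater than $H$ contribute factors of absolute value $1$ to $F$. Hence
\[
v(F(0))\le mhN_\ast(H).
\]
For $z$ outside finitely many residue classes, the other two bounds on $a$ give
\[
v(F(z))\ge m\bigl(hN_j(h)-CjN_j(H)\bigr).
\]
We can choose such a $z$ at which $F$ attains its Gauss norm, and then $v(F(0))\ge v(F(z))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo: deg}]
Let $N\ge1$ be such that $q_N\ne0$. We must show that $\deg Q(0,T)\ge N$. The Gauss valuation of $q_N$ on $\mathbb D_j$ is $O(j)$ and all slopes are nonnegative. So $N_j(j^2)\ge N$ for $j$ large.

Consider the scales $h_k=j^2M^k$ with $k\ge0$ and $2Mh_k<p^j$. There are at least $cj$ of them. An exponent has at most one representative modulo $p^j$ of absolute value less than $p^j/2$, so \eqref{eq: gap} fails for at most $n$ scales. The ratios $N_j(h_{k+1})/N_j(h_k)$ are at least $1$, and by \eqref{eq: growth} their product is at most $p^{Cj}$. Hence some $h=h_k$ satisfies both \eqref{eq: gap} and $N_j(Mh)\le CN_j(h)$, with $C$ independent of $j$. Since $h\ge j^2$, Lemma~\ref{lemma: count} gives
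\[
\deg Q(0,T)\ge N_\ast(H)\ge(1-C/j)N_j(h)\ge(1-C/j)N.
\]
We conclude by letting $j$ tend to infinity.
\end{proof}

\section{The eigenvariety} \label{sec: eigen}
We now adopt the notation and the assumptions of \cite{Bra}. In particular $G$ is the group of the PEL datum, $F$ is the center of its simple algebra, and $F_0$ is the maximal totally real subfield of $F$. Let $P$ be the Fredholm determinant of $\U$ on families of cuspforms. It is a Fredholm series over $\mc W$, and $\mc E$ is finite and surjective over its zero locus \cite[\S5.4]{Bra}. We identify $\mathbb C$ with $\overline\Q_p$.

\subsection{Classical points}
Fix a maximal torus and a Borel subgroup $\mathrm T\subset\mathrm B$ of $G_{\Q_p}$, with Iwahori subgroup $\mathrm{Iw}$ and half sum of the positive roots $\rho$. Let $\Xi$ be the group of cocharacters of $\mathrm T$ defined over $\Q_p$.

A classical cuspform of sufficiently regular algebraic weight $\kappa$ generates holomorphic discrete series of infinitesimal character $\nu+\rho$. The dominant weight $\nu$ is an affine function of $\kappa$, and its restriction to $\mathrm T(\Z_p)$ varies analytically over $\mc W$. The correspondences of \cite[\S4.2]{Bra}, together with the center, give commuting operators $\U_\xi$ on families, for $\xi\in\Xi$ dominant (compare \cite[\S1.4 and \S6]{BP}). They are multiplicative in $\xi$, and on classical forms they are normalized by
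\[
\U_\xi=p^{\langle\nu,\xi\rangle}[\mathrm{Iw}\,\xi(p)\,\mathrm{Iw}].
\]
Up to an invertible function of the weight, a power of $\U$ is $\U_{\xi_0}$, with $\xi_0$ strictly dominant. Let $\mc H$ be the spherical Hecke algebra outside a finite set containing $2$, $p$, and the bad primes. We take its coefficients in the ring of integers of a large finite extension of $\Q_p$.

Each connected component of $\mc W$ is an increasing union of closed polydisks containing an algebraic weight. Let $\mc U$ be one of them. Let $\mc X$ be the normalization of the eigenvariety over $\mc U$ for the algebra generated by $\mc H$, $\U$, and the $\U_\xi$. Its image in $\mc U\times\mathbb A^1$ is the zero locus of $P$. We write $\psi$ for its universal system of eigenvalues. We set $u=\psi(\U)$, after multiplying $\U$ by a constant so that $|u|\le1$. The map $\xi\mapsto\psi(\U_\xi)$ extends to a homomorphism $\lambda\colon\Xi\to\mc O(\mc X)^\ast$.

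We say that $y\in\mc X$ is \emph{classical} if it has regular algebraic weight and $\psi_y$ occurs in a cuspidal automorphic representation $\pi$ as above, with $\pi_p$ unramified. Then $\pi_p$ is a constituent of the normalized induction of the unramified character $\mu$ defined by
\begin{equation} \label{eq: mu}
\lambda(\xi)(y)=p^{\langle\nu+\rho,\xi\rangle}\mu(\xi(p)).
\end{equation}

\begin{lemma} \label{lemma: dense}
Every irreducible component of $\mc X$ has a point of algebraic weight. Every such point has a basis of affinoid neighbourhoods in which the classical points, even those with $\nu$ as regular as we wish, are Zariski dense.
\end{lemma}
\begin{proof}
By \cite[\S6.4]{Che}, each component has Zariski open image in $\mc U$, and each point has a basis of irreducible affinoid neighbourhoods that are finite over a polydisk. Very regular algebraic weights are Zariski dense in any polydisk containing an algebraic weight. On such a neighbourhood the valuations of the $\lambda(\xi)$ are bounded. So a point of sufficiently regular algebraic weight comes from a classical cuspform, by \cite[\S6]{Bra} and, for cuspidality, \cite[\S1.3]{BP}. Formula \eqref{eq: mu} holds for any $\pi_p$ with an Iwahori fixed eigenvector, and it gives $v(\mu(\xi(p)))=-\langle\nu,\xi\rangle+O(1)$. For $\nu$ sufficiently regular the principal series is then irreducible \cite[Proposition~3.5]{Cas}, so $\pi_p$ is unramified.
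\end{proof}

\subsection{Uniform bounds on the eigenvalues}
The third statement below is an analogue of a result of Pan \cite{Pan} for modular curves.
\begin{lemma} \label{lemma: betti}
\leavevmode
\begin{enumerate}
\item Assumption~\ref{ass}(a) holds.
\item For each $\xi\in\Xi$ we have $|v(\lambda(\xi))|\le C(1+\slope)$ on $\mc X$. If $\xi$ is strictly dominant, then $v(\lambda(\xi))\ge c\slope-C$.
\item The functions in $\psi(\mc H)$ are bounded by $1$, and their closure $\mc K$ for the supremum norm on $\mc X$ is a compact ring.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Borel--Serre complex of overconvergent cohomology, see \cite[\S\S3--4]{Urb} and \cite[\S2]{Han}. For a coefficient module $\mc M$, the complex $C^\bullet(\mc M)$ is a finite sum of copies of $\mc M$. Each element $T$ of $\mc H$ lifts to an endomorphism $\widetilde T$ given by a matrix over the group ring of $\mathrm{Iw}$, independent of $\mc M$. The $\U_\xi$ lift similarly, using $\mathrm{Iw}\,\xi(p)\,\mathrm{Iw}$.

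We take for $\mc M$ the analytic induction to $\mathrm{Iw}$ of the universal weight over $\mc U$, with a fixed radius of analyticity. It is an orthonormalizable $\mc O(\mc U)$-module. All the lifts have norm at most $1$, and $\widetilde\U_{\xi_0}$ is completely continuous. In dominant algebraic weight $\mc M$ contains the algebraic representation, and cuspforms of regular weight contribute to the cohomology of the latter.

Let $T$ be an element of $\mc H$ or some $\U_\xi$, and let $m\ge0$. By what we have just recalled, $\det(1-Z\widetilde\U_{\xi_0}\widetilde T^m)$ vanishes at $Z=\psi_y(\U_{\xi_0}T^m)^{-1}$ for every classical $y$ with $\psi_y(T)\ne0$. By Lemma~\ref{lemma: dense}, the same holds at every $y$ with $\psi_y(T)\neq0$. Letting $m\to\infty$ we obtain
\begin{equation} \label{eq: radius}
|\psi_y(T)|\le\|\widetilde T\|\qquad\text{for all }y\in\mc X.
\end{equation}

The operator $\widetilde\U_{\xi_0}$ is divisible by $p^i$ on monomials of degree $i$, and there are polynomially many monomials of degree at most $i$. So it has at most $h^C$ eigenvalues of slope at most $h$, for $h\ge2$. Taking $T=1$ gives (1).

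By \eqref{eq: radius}, the linear form $\xi\mapsto v(\lambda(\xi)(y))$ is nonnegative on the dominant cone. For any $\xi$, the elements $N\xi_0\pm\xi$ are dominant for $N$ large. If $\xi$ is strictly dominant, so is $N\xi-\xi_0$. This gives (2).

Given $m$, some open normal subgroup $\mathrm{Iw}'$ acts trivially on the unit ball of $\mc M$ modulo $p^m$. Let $\Lambda$ be the group ring of $\mathrm{Iw}/\mathrm{Iw}'$ modulo $p^m$. The elements of $\mc H$ that act null-homotopically on the complex of finite free $\Lambda$-modules $C^\bullet(\Lambda)$ form an ideal of finite index. For $T$ in this ideal, we lift the homotopy and subtract it from $\widetilde T$. The new lift has norm at most $p^{-m}$. By \eqref{eq: radius} the set $\psi(\mc H)$ is totally bounded, and (3) follows.
\end{proof}

\subsection{Galois representations}
The kernel of the similitude of $G$ is the restriction of scalars from $F_0$ of an inner form of a unitary group in $N$ variables, or of $\mathrm{Sp}_{N-1}$. Let $K/\Q_p$ be unramified, of degree $f$, and large enough to split $G$ and $F$. For each $\tau\colon F\to K$, let $e^\tau_1,\dots,e^\tau_N\in X_\ast(\mathrm T)$ be the weights, in decreasing order, of the corresponding standard representation of the dual group. We set
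\[
\xi_i^\tau=\sum_{\sigma\in\mathrm{Gal}(K/\Q_p)}\sigma e_i^\tau\in\Xi.
\]
We use the following known result. It is obtained by restricting $\pi$ to the kernel of the similitude and applying the weak transfer to $\mathrm{GL}_N$ of \cite[\S\S2.5 and 3.2]{Shi}, whose hypothesis is supplied by \cite{Hal}. For the Galois representations of the cuspidal factors of the transfer and their properties at $p$, see \cite[Theorem~2.1.1]{BLGGT}.

\begin{teono}
Let $y$ be a classical point. There is a continuous representation $r_y\colon G_F\to\mathrm{GL}_N(\overline\Q_p)$ with the following properties.
\begin{enumerate}
\item At the places above the primes occurring in $\mc H$ it is unramified, and it corresponds to the standard transfer of the Satake parameter of $\pi$, twisted by $|\det|^{(1-N)/2}$.
\item Its restriction $r_y^\tau$ to $G_K$ via $\tau$ is crystalline. The eigenvalues of $\varphi^f$ are the $p^{f(N-1)/2}\mu(\xi_i^\tau(p))$, and the Hodge filtration at $\sigma$ jumps at the integers $k^\tau_{i,\sigma}=\frac{N-1}2-\langle\nu+\rho,\sigma e_i^\tau\rangle$.
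\end{enumerate}
\end{teono}

\begin{prop} \label{prop: ass}
There is a pseudocharacter $t$ on $\mc X$ that satisfies Assumption~\ref{ass}.
\end{prop}
\begin{proof}
The coefficients of the characteristic polynomials of Frobenius elements are given by elements of $\mc H$. The compact ring $\mc K$ embeds in the product of the residue fields of the classical points. By Chebotarev's theorem, the $r_y$ are therefore interpolated by a continuous determinant of $G_F$ with values in $\mc K$, see \cite[Example~2.32]{Che2}. Let $t^\tau$ be its restriction to $G_K$ via $\tau$.

The ring $\mc K$ is a finite product of local profinite rings, and the deformation rings of residual determinants of $G_K$ are noetherian \cite[Proposition~3.7]{Che2}. Generators of their maximal ideals map to topologically nilpotent elements of $\mc K$, that is, to functions of supremum norm less than $1$. Hence $t^\tau$ is pulled back from a reduced affinoid.

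At a classical point, let $\eta_i^\tau$ be the crystalline character of $G_K$ with jumps $k^\tau_{i,\sigma}$ and with $\varphi^f=p^{\sum_\sigma k^\tau_{i,\sigma}}$. As a character of $K^\ast$, it is trivial on $p$ and it is given on the units by the weight, up to a fixed character. So it extends to $\eta_i^\tau\colon G_K\to\mc O(\mc U)^\ast$. By \eqref{eq: mu}, the eigenvalues of $\varphi^f$ for $r_y^\tau$ are the $p^{\sum_\sigma k^\tau_{i,\sigma}}\lambda(\xi_i^\tau)(y)$.

Suppose that $y$ lies in a fixed affinoid and that $\nu$ is sufficiently regular. These eigenvalues are then distinct, and weak admissibility forces the span of the first $i$ eigenvectors to have the $i$ smallest jumps. Hence the semisimplification of $r_y^\tau$ is strictly trianguline in the sense of \cite[\S6.3]{KPX}, with graded pieces $\Drig(\eta_i^\tau)(\lambda(\xi_i^\tau))$.

Let $\Sigma\subset\mc X$ be the set of points where this holds, for all $\tau$, for the semisimple representation attached to $t^\tau$. Let $Y$ be an irreducible affinoid open in which $\Sigma$ is Zariski dense. By \cite[Lemma~7.8.11]{BC}, on a dense Zariski open of a normal finite cover of $Y$, each $t^\tau$ comes from a locally free family $V^\tau$ with semisimple fibers, which extends to a blow-up of the cover. By \cite[Corollary~6.3.10]{KPX}, on a smaller dense Zariski open the triangulations are strict and vary in a family. In particular $\Sigma$ contains a dense Zariski open of $Y$, so it is dense in every irreducible affinoid open meeting $Y$. By Lemma~\ref{lemma: dense} and the connectedness of the components of $\mc X$, the above applies to every $Y$.

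Finally, let $V$ be the twist of $\bigotimes_\tau\bigotimes_{i=1}^N\wedge^iV^\tau$ by the inverse of $\prod_{\tau,i}\eta_1^\tau\cdots\eta_i^\tau$, and let $t$ be the corresponding pseudocharacter. It satisfies (b). The family $V$ has semisimple fibers and inherits a triangulation. We have $\eta_1=1$, each $\alpha_i$ is a value of $\lambda$, and $\alpha_1=\lambda(\xi)$ for the strictly dominant cocharacter $\xi=\sum_{\tau,i}(N+1-i)\xi^\tau_i$. Now (a) and (c) follow from Lemma~\ref{lemma: betti}.
\end{proof}

\subsection{The main theorem}
\begin{teo} \label{teo: main}
Let $\mc U$ be a connected affinoid open, or a connected component, of $\mc W$. Let $Q$ be a Fredholm series over $\mc U$ that divides $P$. Then $\deg Q(\chi,T)=\deg Q$ for all $\chi\in\mc U(\Cp)$.
\end{teo}
\begin{proof}
Let $q_m$ be a nonzero coefficient of $Q$. Since $\mc U$ is smooth and connected, there is a small one-dimensional disk centered at $\chi$ on which $q_m$ does not vanish identically. It lies in one of the polydisks considered above. Proposition~\ref{prop: ass} and Theorem~\ref{teo: deg} give $\deg Q(\chi,T)\ge m$.
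\end{proof}

The two theorems of the introduction are contained in the following corollaries.

\begin{coro} \label{coro: surj}
Let $\mc U$ be as in Theorem~\ref{teo: main} and let $\mc C$ be an irreducible component of $\mc E\times_{\mc W}\mc U$. Then $\mc C(\Cp)\to\mc U(\Cp)$ is surjective. Either $\mc C\to\mc U$ is finite, or all its fibers are infinite.
\end{coro}
\begin{proof}
By \cite[Proposition~6.4.2]{Che}, $\mc C$ is finite and surjective over the zero locus of an irreducible factor $Q\ne1$ of $P$. If $Q$ is a polynomial, then its leading coefficient vanishes nowhere, so its zero locus is finite and surjective over $\mc U$. Otherwise no $Q(\chi,T)$ is a polynomial, so each of them has infinitely many zeros.
\end{proof}

\begin{coro}
Let $f\in\mathrm S^{\dagger\chi}$ be an eigenform of finite slope and let $\mc U$ be a connected affinoid open containing $\chi$. There are an irreducible affinoid $\mc V$ and a morphism $\mc V\to\mc E$ whose image contains the point of $f$, such that $\mc V$ surjects onto $\mc U$ with finite fibers.
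\end{coro}
\begin{proof}
Let $\mc C$ be the normalization of an irreducible component of $\mc E\times_{\mc W}\mc U$ through the point of $f$, and let $Q$ be the corresponding factor of $P$. By Theorem~\ref{teo: main} the coefficients $q_m$, for $m\ge1$, generate the unit ideal of $\mc O(\mc U)$. So the smallest slope of $Q(\chi',T)$ is bounded as $\chi'$ varies in $\mc U$. For $h$ large, the affinoid $\mc C^{\le h}$ where the slope is at most $h$ therefore surjects onto $\mc U$ and contains a point above that of $f$. Since $\mc C$ is connected, $\mc C^{\le h}$ lies in a single connected component of some $\mc C^{\le h'}$. We take this component as $\mc V$.
\end{proof}

\begin{coro}
Every fiber of $\mc E(\Cp)\to\mc W(\Cp)$ is infinite.
\end{coro}
\begin{proof}
By Theorem~\ref{teo: main}, it is enough to show that $P$ has infinite degree over each connected component $\mc W_0$. Since $p$ is odd and unramified, $\mc W_0$ contains a dominant algebraic weight $\kappa$. It also contains the weights of $\underline\omega^\kappa\otimes(\det\underline\omega)^m$ for $m$ sufficiently divisible. As $\det\underline\omega$ is ample on the minimal compactification, the spaces of classical cuspforms of Iwahoric level of these weights have unbounded dimension. They embed in the overconvergent cuspforms \cite[\S3.2]{Bra}. The operator $\U$ is invertible on them, because double cosets are invertible in the Iwahori--Hecke algebra.
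\end{proof}

\begin{rmk}
The valuative criterion is a special case of Theorem~\ref{teo: deg}. Consider a morphism $\mathbb D\setminus\{0\}\to\mc E$ whose weight extends to $\mathbb D$. The eigenvalue $u$ is bounded, so it extends too. Then $1-u(x)T$ has its zeros in the zero locus of $P$, so $u(0)\ne0$. Since $\mc E$ is finite over $\mc W\times\mathbb A^1$, the morphism extends to $\mathbb D$.
\end{rmk}

\begin{rmk}
The ordinary locus and the moduli problem play no role beyond the construction of $\mc E$. For instance, the arguments of this section apply to the eigencurve, with the Galois representations of Deligne. So its irreducible components, shown in \cite[Theorem~B]{CM} to miss at most finitely many weights of their component of $\mc W$, miss none.
\end{rmk}

\end{document}
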